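# The sharp isoperimetric inequality for minimal submanifolds in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact $n$-dimensional minimal submanifold of $\mathbb R^N$ satisfies the isoperimetric inequality of $\mathbb R^n$, with no restriction on the codimension. More generally, we find the best constants in the Michael–Simon inequality and in Allard's isoperimetric inequality for varifolds. Flat round balls are the only equality cases of the latter. We also prove $L^2\ge 4\pi A+A^2$ for all compact minimal surfaces in hyperbolic space. The proofs replace the ABP method by an envelope of Kelvin transforms of potentials.

## 1. Introduction

Following Cabré's proof of the classical isoperimetric inequality [6], Cabré and Ros-Oton [7] obtained sharp isoperimetric and Sobolev inequalities with monomial weights by the Alexandroff–Bakelman–Pucci (ABP) method. The best-known problem to which this method has since been applied is the conjecture that every compact minimal submanifold $\Sigma^n\subset\mathbb R^N$ satisfies
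$$|\partial\Sigma|\ge n\,\omega_n^{1/n}|\Sigma|^{(n-1)/n}.$$
Here $\omega_n$ is the volume of the unit ball of $\mathbb R^n$.

### Previous results

Carleman [8] proved the conjecture for minimal discs in 1921. Li–Schoen–Yau [15] and Choe [10] proved it for surfaces under connectivity assumptions on the boundary. Almgren [3] proved it for area minimizers. Allard [2] and Michael–Simon [17] proved it in general with a non-sharp constant.

Brendle [5] used the ABP method to prove the conjecture in codimension at most two. In higher codimension his constant is not sharp, and it tends to zero as $N\to\infty$. Han and Xu [13] recently reached codimension four, which is the known range recorded in [9, 21].

Tsiamis [20] and Gaudet [12] proved versions for integral varifolds that are sharp in codimension two. Santilli's preprint [18] also concerns the varifold inequality; I have not been able to compare its statement with Theorem 2 below.

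In arbitrary codimension, some consequences of the conjecture are known. Case and Mengesha [9] proved the sharp $L^2$ Michael–Simon inequality. Xu and Zhu [21] proved the sharp $L^p$ Sobolev inequality on minimal submanifolds for $2\le p<n$.

### New results

Throughout, $2\le n\le N$. Submanifolds are smooth and immersed, and $H$ is the trace of the second fundamental form.

**Theorem 1.** Every compact $n$-dimensional submanifold $\Sigma$ of $\mathbb R^N$, with or without boundary, satisfies
$$|\partial\Sigma|+\int_\Sigma|H|\ \ge\ n\,\omega_n^{1/n}|\Sigma|^{(n-1)/n}.$$
Equality holds if and only if $\Sigma$ is a round ball in an affine $n$-plane.

No regularity is needed. Let $\mathbb G$ be the set of $n$-dimensional subspaces of $\mathbb R^N$, identified with their orthogonal projections $P$. An $n$-varifold is a Radon measure $V$ on $\mathbb R^N\times\mathbb G$. Write $\|V\|$ for its projection to $\mathbb R^N$ and $\mathbf M(V)$ for its total mass. Put
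$$|\delta V|=\sup\Big\{\int\operatorname{tr}(P\,DX)\,dV:\ X\in C^1_c(\mathbb R^N;\mathbb R^N),\ |X|\le1\Big\}.$$
For a measure $\nu$, let $\Theta_*(\nu,x)=\liminf_{t\to0}\nu(B_t(x))/(\omega_nt^n)$.

**Theorem 2.** Let $V$ be an $n$-varifold in $\mathbb R^N$ with $0<\mathbf M(V)<\infty$ and $\Theta_*(\|V\|,x)\ge1$ for $\|V\|$-almost every $x$. Then
$$|\delta V|\ge n\,\omega_n^{1/n}\,\mathbf M(V)^{(n-1)/n}.$$
Equality holds if and only if $V$ is a flat round ball of multiplicity one.

**Corollary 3.** Let $\Sigma$ be as in Theorem 1.

(a) Every $f\in C^\infty(\Sigma)$ satisfies the sharp Michael–Simon inequality
$$\int_\Sigma\big(|\nabla f|+|f||H|\big)+\int_{\partial\Sigma}|f|\ \ge\ n\,\omega_n^{1/n}\|f\|_{L^{n/(n-1)}(\Sigma)}.$$

(b) Suppose $\Sigma$ is minimal. For functions supported in its interior, the Faber–Krahn inequality and the $L^p$ Sobolev inequalities, for all $1<p<n$, hold with the Euclidean constants.

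(c) Let $k\le n$ and let $A_1,\dots,A_k$ be positive integers. Put $x^A=x_1^{A_1}\cdots x_k^{A_k}$ and $D=n+\sum A_i$. If $\Sigma\subset\{x_1,\dots,x_k>0\}$, then
$$\int_{\partial\Sigma}x^A+\int_\Sigma\big|H-(\nabla\log x^A)^\perp\big|\,x^A\ \ge\ D\Big(\int_{B_1^*}x^A\Big)^{1/D}\Big(\int_\Sigma x^A\Big)^{(D-1)/D},$$
where $B_1^*=\{x\in\mathbb R^n:|x|<1,\ x_1,\dots,x_k>0\}$. This is the constant of [7], now in every codimension.

For surfaces the method also works in hyperbolic space $\mathbb H^N$, of curvature $-1$. Choe and Gulliver [11] proved the next inequality for minimal surfaces with radially connected boundary. Totally geodesic round discs give equality.

**Theorem 4.** Every compact surface $\Sigma$ in $\mathbb H^N$ satisfies
$$\Big(|\partial\Sigma|+\int_\Sigma|H|\Big)^2\ge4\pi|\Sigma|+|\Sigma|^2.$$

We do not prove Brendle's stronger form of (a), with integrand $\sqrt{|\nabla f|^2+f^2|H|^2}$. Nor do we treat noninteger exponents in (c).

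### The method

Write $\Delta_P\varphi=\operatorname{tr}(P\,D^2\varphi)$. The Euclidean results all follow from the next statement, in which no submanifold appears.

**Theorem 5.** Let $\mu$ be a compactly supported positive measure on $\mathbb R^N$ with total mass $M\in(0,1)$. Let $\varepsilon>0$ and put
$$\sigma(x,P)=\int\frac{\varepsilon^2+|P^\perp(x-\zeta)|^2}{(\varepsilon^2+|x-\zeta|^2)^{(n+2)/2}}\,d\mu(\zeta).$$
For every $L>1$ there is an $L$-Lipschitz function $w:\mathbb R^N\to\mathbb R$ such that, for every $P\in\mathbb G$,
$$\Delta_Pw\ge n\min\{1,\sigma(\cdot,P)\}\quad\text{in the sense of distributions.}$$

When $\mu$ is the volume measure of $\Sigma$ divided by $\omega_n$, we have $\liminf_{\varepsilon\to0}\sigma\ge1$ in the interior of $\Sigma$. The divergence theorem for $\nabla w$ then gives the isoperimetric inequality.

The $n$-dimensional Newtonian potential of $\mu$ has the required lower bound on $\Delta_P$, but its gradient may be too large. We reduce the gradient by taking an envelope of Kelvin transforms. For $n=2$ this is the whole proof (Section 3). For $n\ge3$ we combine the potential with a second function, built from a conformal metric (Sections 4 and 5).

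The argument draws on the Ahlfors–Beurling estimate for the Cauchy transform [1], on moving spheres [16], and on sup-convolutions and support functions from viscosity theory. Functions with $\Delta_P\varphi\ge0$ for all $P$ are the $n$-plurisubharmonic functions of Harvey–Lawson [14]. Brendle [4] used an ambient vector field to prove a sharp area bound in any codimension.

## 2. Three elementary tools

### Supports

A *support* of $w$ at $x$ is a smooth function $\varphi$, defined near $x$, with $\varphi\le w$ and $\varphi(x)=w(x)$.

**Lemma 6.** Let $w$ be continuous on $\mathbb R^N$, and let $f$ be continuous on $\mathbb R^N\times\mathbb G$. Suppose that at each $x$ the function $w$ has

- a support $\varphi$ with $|\nabla\varphi(x)|\le L$, and
- a support $\psi$ with $\Delta_P\psi(x)\ge f(x,P)$ for all $P$.

Then $w$ is $L$-Lipschitz, and $\Delta_Pw\ge f(\cdot,P)$ in distributions.

*Proof.* Along a line with arclength parameter $t$, the continuous function $w+Lt$ has nonnegative lower right Dini derivative everywhere. So it is nondecreasing, and $w$ is $L$-Lipschitz.

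Let $B$ be a ball in a translate of $P$, and put $u=w-\frac1{2n}(\inf_Bf(\cdot,P))|x|^2$. At each point of $B$, the function $u|_B$ has a support with nonnegative Laplacian at that point. Hence $u-u_0+\eta|x|^2$ has no local maximum when $u_0$ is harmonic and $\eta>0$. So $u|_B$ is subharmonic. Since $B$ is arbitrary and $f$ is continuous, $\Delta w\ge f(\cdot,P)$ on every translate of $P$. Fubini's theorem finishes the proof. ∎

### Round quadratics and inversions

A *round quadratic* is a nonzero, nonnegative polynomial whose Hessian is a constant multiple of the identity. It is either a positive constant or a positive multiple of
$$U(x)=|x-\zeta|^2+\varepsilon^2,\qquad\varepsilon\ge0.$$
Put $m=(n-2)/2$. Wherever $U>0$, differentiation gives
$$\Delta_P\big(\tfrac12\log U\big)=\frac{n-2}{U}+2\,\frac{\varepsilon^2+|P^\perp(x-\zeta)|^2}{U^2}\ge0,\tag{1}$$
and, if $n\ge3$,
$$\Delta_P\Big(-\frac{U^{-m}}{2m}\Big)=n\,\frac{\varepsilon^2+|P^\perp(x-\zeta)|^2}{U^{m+2}}\ge0.\tag{2}$$

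For the sphere with centre $c$ and radius $R$, write
$$I(x)=c+R^2\frac{x-c}{|x-c|^2},\qquad\rho(x)=\frac{|x-c|}{R}.$$
Then
$$U^I:=\rho^2\cdot(U\circ I)=\frac{U(c)}{R^2}|x-c|^2-2\langle x-c,\zeta-c\rangle+R^2\tag{3}$$
is again a round quadratic. It is everywhere positive if $\varepsilon>0$.

### A parametrization of inversions

For $x,p\in\mathbb R^N$ and $0<r\le1$, put
$$Y(x,r,p)=x+\frac{\sqrt{1-r^2}}{r}\,p.$$
Note that
$$r(1+|Y|)\le1+|x|+|p|.\tag{4}$$

**Lemma 7.** Let $x\in\mathbb R^N$, $0\le r<1$ and $p\ne0$. Take the inversion with
$$c=x-\frac{rp}{\sqrt{1-r^2}},\qquad R=\frac{|p|}{\sqrt{1-r^2}}.$$
Then $\rho(x)=r$. For every $x'$ with $0<\rho(x')<1$ there is $p'$ such that
$$Y(x',\rho(x'),p')=I(x'),\qquad|p'|^2=R^2-|x'-c|^2.$$
If $r>0$ and $x'=x$, then $p'=p$.

*Proof.* With $\rho=\rho(x')$ we have $I(x')-x'=(\rho^{-2}-1)(x'-c)$. Take $p'=\rho^{-1}\sqrt{1-\rho^2}\,(x'-c)$. ∎

**Lemma 8.** Fix $x$ and $\kappa>0$, and let $\Phi(y,r)$ be of class $C^1$. Suppose $(r,p)\in(0,1]\times\mathbb R^N$ locally maximizes
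$$\Phi(Y(x,r,p),r)-\tfrac\kappa2|p|^2,$$
and that $a:=r\,\partial_r\Phi>0$ at $(Y(x,r,p),r)$. Then, at this point,
$$\kappa|p|^2=a(1-r^2),\qquad|\nabla_y\Phi|\le r\sqrt{\kappa a}.$$

*Proof.* If $r<1$, use $(y,r)$ as variables, so that $|p|^2=r^2|y-x|^2/(1-r^2)$. Stationarity in $r$ gives $a=\kappa|p|^2/(1-r^2)$. Stationarity in $y$ gives
$$|\nabla_y\Phi|^2=\frac{\kappa^2r^2|p|^2}{1-r^2}=\kappa ar^2.$$

If $r=1$, then $Y=x$ for all $p$, so $p=0$. Compare with $(\sqrt{1-t},\sqrt t\,\xi)$ and let $t\downarrow0$. This gives $\langle\nabla_y\Phi,\xi\rangle\le\frac a2+\frac\kappa2|\xi|^2$ for every $\xi$. Take $\xi=\nabla_y\Phi/\kappa$. ∎

In Sections 3–5, $\mu$ and $\varepsilon$ are as in Theorem 5, and $U_\zeta(x)=|x-\zeta|^2+\varepsilon^2$.

## 3. Proof of Theorem 5 for $n=2$

Let $v=\frac12\int\log U_\zeta\,d\mu(\zeta)$. By (1), $\Delta_Pv=2\sigma$. Define
$$w(x)=\max_{0<r\le1,\ p\in\mathbb R^N}\Big\{v(Y(x,r,p))+\log r-\tfrac12|p|^2\Big\}.$$
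We have $v(y)\le M\log(1+|y|)+C$. By (4), the expression in braces is at most
$$(1-M)\log r+M\log(1+|x|+|p|)-\tfrac12|p|^2+C.$$
So for bounded $x$ the parameters may be restricted to a compact set. The maximum is therefore attained, and $w$ is continuous.

Fix $x$ and a maximizer $(r,p)$. By Lemma 8, $|p|^2=1-r^2$ and $|\nabla v(Y)|\le r$. Keeping $(r,p)$ fixed and varying $x$ gives a support whose gradient at $x$ has norm at most $1$.

If $r=1$, this support is $v$ itself, and $\Delta_Pv=2\sigma$.

If $r<1$, then $p\neq0$, and Lemma 7 gives the support
$$\psi(x')=\tfrac12\int\log U_\zeta^I(x')\,d\mu(\zeta)+(1-M)\log\rho(x')+\tfrac12\big(|x'-c|^2-R^2\big).$$
By (1) and (3), $\Delta_P\psi\ge2$ for all $P$. Lemma 6 now proves the theorem, even with $L=1$. ∎

## 4. An auxiliary function for $n\ge3$

Let
$$h=\int U_\zeta^{-m}\,d\mu(\zeta).$$
By (2), $\Delta_P(-h/2m)=n\sigma$.

**Proposition 9.** There are $\beta\in(0,1)$ and a continuous function $b$ on $\mathbb R^N$ with the following properties. First, $b(y)\le\beta\log(1+|y|)+C$. Second, at every $y$ the function $b$ has a support
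$$\varphi(y')=\beta\log|y'-y_0|+E(y'),\qquad y_0\ne y,$$
such that
$$\nabla E(y)=0,\qquad\Delta_PE(y)\ge0\ \text{ for all }P,\qquad|\nabla\varphi(y)|^{2m}\ge h(y).$$

*Proof.* **Step 1: a differential inequality.** Put $v=-\frac1{2m}\log h$. Then
$$\nabla v=\frac1h\int U_\zeta^{-m}\,\frac{x-\zeta}{U_\zeta}\,d\mu(\zeta).$$
By Cauchy–Schwarz, $|P^\perp\nabla v|^2\le\sigma/h$. Therefore
$$\Delta_Pv=\frac{n\sigma}h+(n-2)|P\nabla v|^2\ \ge\ n|\nabla v|^2-2|P\nabla v|^2\qquad\text{for all }P.\tag{5}$$

**Step 2: definition of $b$.** Put $t=e^{-v}=h^{1/(2m)}$. As $|y|\to\infty$, we have $|y|\,t(y)\to M^{1/(2m)}<1$. Choose $\beta<1$ and $R_0>0$ such that
$$|y|\,t(y)\le\beta\quad\text{for }|y|\ge R_0.\tag{6}$$
Let $d$ be the distance of the smooth metric $t^2|dy|^2$. Since $t\ge c_0/(1+|y|)$ for some $c_0>0$,
$$d(y,y_1)\ge c_0\,\big|\log(1+|y_1|)-\log(1+|y|)\big|.$$
In particular the metric is complete. For $\tau>0$ define
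$$b(y)=\max_{y_1\ne0}\big\{\beta\log|y_1|-\tau\,d(y,y_1)^2\big\}.$$
The distance estimate shows that the maximum is attained, that $b$ is continuous, and that $b(y)\le\beta\log(1+|y|)+C$.

Fix $\tau$ so small that $b\ge\beta\log R_0$ everywhere. This is possible: take $y_1=y$ when $|y|\ge R_0$, and a fixed $y_1$ of norm $2R_0$ otherwise. Every maximizer then satisfies $|y_1|\ge R_0$.

**Step 3: a variation of curves.** Fix $y$, a maximizer $y_1$, and a constant-speed minimizing geodesic $\gamma:[0,1]\to\mathbb R^N$ from $y$ to $y_1$. The energy
$$\mathcal E(\tilde\gamma)=\int_0^1e^{-2v(\tilde\gamma)}|\dot{\tilde\gamma}|^2$$
of any curve is at least the squared distance between its endpoints, with equality for $\gamma$.

Along $\gamma$, put $T=\dot\gamma$, $G=\nabla v(\gamma)$ and
$$W\xi=\langle G,\xi\rangle T-\langle T,\xi\rangle G.$$
The matrix $W$ is skew-symmetric, and its squared operator norm is $|G|^2|T|^2-\langle G,T\rangle^2$. Solve the matrix equation
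$$\dot\Lambda=\big(\langle G,T\rangle\,\mathrm{Id}+W\big)\Lambda,\qquad\Lambda(0)=\mathrm{Id}.$$
Then $\Lambda=\lambda O$, where $O$ is orthogonal and $\lambda=t(y)/t(\gamma)$. For $\xi\in\mathbb R^N$, the field $J=\Lambda\xi$ satisfies
$$\langle\dot J,T\rangle=\langle G,J\rangle|T|^2,\qquad|\dot J|^2\le|G|^2|T|^2|J|^2.$$
Taylor expansion, using the first relation, gives
$$e^{-2v(\gamma+J)}|T+\dot J|^2=e^{-2v(\gamma)}\Big[|T|^2+|\dot J|^2-|T|^2\big(2\langle G,J\rangle^2+D^2v(J,J)\big)\Big]+O(|\xi|^3).$$
There is no term linear in $\xi$. Sum the quadratic terms in the bracket over an orthonormal basis of $P$, and write $P'$ for the plane $O(P)$. By the second relation and (5), the sum is at most
$$\lambda^2|T|^2\big(n|G|^2-2|P'G|^2-\Delta_{P'}v\big)\le0.$$
Hence the smooth function $e(\xi)=\mathcal E(\gamma+\Lambda\xi)$ satisfies $\nabla e(0)=0$, and $\Delta_Pe(0)\le0$ for all $P$.

**Step 4: the support.** The curve $\gamma+\Lambda\xi$ joins $y+\xi$ to $y_1+\Lambda(1)\xi$. So
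$$\varphi(y+\xi)=\beta\log|y_1+\Lambda(1)\xi|-\tau e(\xi)$$
is a support of $b$ at $y$. It has the stated form, with
$$y_0=y-\Lambda(1)^{-1}y_1,\qquad E(y+\xi)=\beta\log\lambda(1)-\tau e(\xi).$$
Finally, by (6),
$$|\nabla\varphi(y)|=\frac{\beta\lambda(1)}{|y_1|}=\frac{\beta\,t(y)}{|y_1|\,t(y_1)}\ge t(y).\qquad∎$$

## 5. Proof of Theorem 5 for $n\ge3$

For $0\le s\le1$ and $q\in\mathbb R^N$, put
$$K(x,s,q)=\int\Big(\big|s(x-\zeta)+\sqrt{1-s^2}\,q\big|^2+s^2\varepsilon^2\Big)^{-m}d\mu(\zeta).$$
This is a continuous function with values in $(0,\infty]$, infinite only when $(s,q)=(0,0)$. Moreover,
$$K(x,s,q)=s^{-2m}h(Y(x,s,q))\quad(s>0),\qquad K(x,0,q)=M|q|^{-2m}.$$

For $0<\kappa\le1$, define $\kappa'$ by
$$m\kappa+\kappa'=m+1.$$
By convexity of $\kappa\mapsto\kappa^{-m}$,
$$\kappa\le1\le\kappa'\le\kappa^{-m}.\tag{7}$$

Fix $\delta>0$ with $1+\delta/(m+1)\le L^2$. Set
$$F_1=b(Y(x,r,p))+\log r-\frac\kappa2|p|^2,\qquad F_2=-\frac{K(x,s,q)}{2m\kappa^m}-\frac{\kappa'}2|q|^2,$$
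$$F=mF_1+F_2-\frac{1+\delta}2\log\kappa.$$
Our function is
$$w(x)=\frac1{m+1}\max F,$$
where the maximum is over $\kappa,r\in(0,1]$, $s\in[0,1]$ and $p,q\in\mathbb R^N$.

### Step 1: the maximum exists and $w$ is continuous

Let $x$ range over a bounded set. In this step, positive constants $c,C$ may depend on that set. The choice $\kappa=r=s=1$, $p=q=0$ gives $F\ge-C$.

By (4) and the growth bound on $b$,
$$b(Y)+\log r\le(1-\beta)\log r+\tfrac12\log\tfrac1\kappa+\tfrac\kappa4|p|^2+C.$$
Also $K\ge c(1+|q|^2)^{-m}$, so
$$\frac K{2m\kappa^m}+\frac{1+|q|^2}4\ge c\,\kappa^{-m/(m+1)}.$$
Since $\kappa'\ge1$, we obtain
$$F\le C+C\log\tfrac1\kappa-c\,\kappa^{-m/(m+1)}+m(1-\beta)\log r-\tfrac{m\kappa}4|p|^2-\tfrac14|q|^2.$$
On a superlevel set of $F$, therefore, $\kappa$ and $r$ stay away from zero, and $p$ and $q$ are bounded. So the parameters may be restricted to a compact set, which proves the claim.

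### Step 2: relations at a maximizer

Fix $x$ and a maximizer $(\kappa,r,p,s,q)$. Put
$$y=Y(x,r,p),\qquad a=\kappa^{-m}K(x,s,q)\in(0,\infty).$$
Let $\varphi$ be the support of $b$ at $y$ from Proposition 9. Then $(r,p)$ locally maximizes $F_1$ with $\varphi$ in place of $b$. Lemma 8, with $\Phi=\varphi(y)+\log r$, gives
$$\kappa|p|^2=1-r^2,\qquad|\nabla\varphi(y)|\le r\sqrt\kappa.\tag{8}$$
Likewise,
$$\kappa'|q|^2=a(1-s^2),\qquad|\nabla_xF_2|\le s\sqrt{\kappa'a}.\tag{9}$$
For $s>0$, this is Lemma 8 with $\Phi(z,s)=-h(z)/(2m\kappa^ms^{2m})$ and with $\kappa'$ in place of $\kappa$. For $s=0$, the first relation follows by varying $|q|$, and $\nabla_xF_2=0$.

By Proposition 9 and (8), $h(y)\le\kappa^mr^{2m}$. Equivalently, $\kappa^{-m}K(x,r,p)\le1$. Replacing $(s,q)$ by $(r,p)$ cannot increase $F_2$. Hence
$$a+m\kappa'|q|^2\le1+m\kappa'|p|^2.\tag{10}$$
Next, $2\kappa\,\partial_\kappa F\ge0$, with equality if $\kappa<1$. Since $d\kappa'/d\kappa=-m$, this reads
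$$a+m\kappa|q|^2\ge1+\delta+m\kappa|p|^2.\tag{11}$$
Subtracting (11) from (10) yields
$$m(\kappa'-\kappa)\big(|p|^2-|q|^2\big)\ge\delta>0.$$
It follows that $\kappa<1$ and $p\ne0$. By (8), also $r<1$. Since $\kappa<1$, (11) is an equality, and with (8) it gives
$$a+mr^2\le m+1+\delta.\tag{12}$$

### Step 3: the gradient bound

Keep all five parameters fixed, replace $b$ by $\varphi$, and vary $x$. This gives a support of $(m+1)w$. By (8), (9), Cauchy–Schwarz and (12), its gradient at $x$ has norm at most
$$mr\sqrt\kappa+\sqrt{\kappa'a}\le\sqrt{m\kappa+\kappa'}\,\sqrt{mr^2+a}\le\sqrt{(m+1)(m+1+\delta)}\le(m+1)L.$$

### Step 4: the Hessian bound

Now keep only $\kappa$ fixed. For $i=1,2$ we find a smooth function $\psi_i$ near $x$ with two properties. At each $x'$, the number $\psi_i(x')$ is a value of $F_i$ at $x'$ for some admissible parameters. At $x'=x$, it is the value at our maximizer.

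*The term $F_1$.* Since $0<r<1$ and $p\ne0$, we may take the inversion of Lemma 7 for $(r,p)$. It shows that
$$b(I(x'))+\log\rho(x')+\tfrac\kappa2\big(|x'-c|^2-R^2\big)$$
has both properties. To make it smooth we replace $b$ by its support $\varphi$, which can only lower its values and does not change the value at $x$. Thus we take
$$\psi_1=\varphi\circ I+\log\rho+\tfrac\kappa2\big(|x'-c|^2-R^2\big).$$
We have
$$\varphi\circ I+\log\rho=\tfrac\beta2\log\big(\rho^2|I-y_0|^2\big)+\tfrac{1-\beta}2\log\rho^2+E\circ I.$$
The first two terms are positive multiples of logarithms of round quadratics that are positive at $x$. They have $\Delta_P\ge0$ by (1). For the third, $\nabla E(y)=0$ gives
$$D^2(E\circ I)(x)=DI(x)^{\mathsf T}D^2E(y)\,DI(x).$$
Since $DI(x)$ is a multiple of an orthogonal matrix, $\Delta_P(E\circ I)(x)\ge0$. Therefore
$$\Delta_P\psi_1(x)\ge n\kappa\quad\text{for all }P.$$

*The term $F_2$ when $s<1$.* By (9), $q\ne0$. Take now the inversion of Lemma 7 for $(s,q)$, and put
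$$\psi_2(x')=-\frac1{2m\kappa^m}\int U_\zeta^I(x')^{-m}\,d\mu(\zeta)+\frac{\kappa'}2\big(|x'-c|^2-R^2\big).$$
Lemma 7 gives both properties. If $s=0$, then $c=x$, and the value at $x$ is correct because $U_\zeta^I(c)=R^2=|q|^2$. By (2) and (3), $\Delta_P\psi_2\ge n\kappa'$.

*The term $F_2$ when $s=1$.* By (9), $q=0$. Take $\psi_2=-h/(2m\kappa^m)$. By (7),
$$\Delta_P\psi_2=n\kappa^{-m}\sigma\ge n\kappa'\sigma.$$

In either case,
$$\psi=\frac1{m+1}\Big(m\psi_1+\psi_2-\frac{1+\delta}2\log\kappa\Big)$$
is a support of $w$ at $x$, and
$$\Delta_P\psi(x)\ge n\,\frac{m\kappa+\kappa'\min\{1,\sigma\}}{m+1}\ge n\min\{1,\sigma(x,P)\}.$$
Lemma 6 completes the proof of Theorem 5. ∎

## 6. The Euclidean inequalities

For a finite positive measure $\nu$ on $\mathbb R^N$, put
$$S_\nu(x,P)=\Theta_*(\nu,x)+\frac1{\omega_n}\int_{\zeta\ne x}\frac{|P^\perp(x-\zeta)|^2}{|x-\zeta|^{n+2}}\,d\nu(\zeta).$$

**Proposition 10.** For every $n$-varifold $V$ of finite mass and every finite positive measure $\nu\ne0$,
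$$n\int\min\{1,S_\nu\}\,dV\le\Big(\frac{\nu(\mathbb R^N)}{\omega_n}\Big)^{1/n}|\delta V|.\tag{13}$$

*Proof.* Let $\mu,\varepsilon,L,w$ be as in Theorem 5. Let $w_\eta$ be a standard mollification of $w$. Let $\chi_R$ be a cutoff with $0\le\chi_R\le1$, $\chi_R=1$ on $B_R$ and $|\nabla\chi_R|\le1/R$. Testing with $X=\chi_R\nabla w_\eta$ gives
$$\int\chi_R\,\Delta_Pw_\eta\,dV\le L|\delta V|+L\,\mathbf M(V)/R.$$
The function $\Delta_Pw_\eta$ is at least the mollification of the bounded continuous function $n\min\{1,\sigma(\cdot,P)\}$. Letting $\eta\to0$, $R\to\infty$ and $L\to1$, we get
$$n\int\min\{1,\sigma\}\,dV\le|\delta V|.\tag{14}$$

Let $k(u)=(1+u^2)^{-(n+2)/2}$, so that $\int_{\mathbb R^n}k(|z|)\,dz=\omega_n$. Then
$$\int\frac{\varepsilon^2\,d\mu(\zeta)}{(\varepsilon^2+|x-\zeta|^2)^{(n+2)/2}}=\int_0^\infty-k'(u)\,\frac{\mu(B_{\varepsilon u}(x))}{\varepsilon^n}\,du.$$
Apply Fatou's lemma to this term and to the remaining term of $\sigma$. It gives $\liminf_{\varepsilon\to0}\sigma\ge S_{\omega_n\mu}$. By Fatou's lemma again, (14) holds with $S_{\omega_n\mu}$ in place of $\sigma$.

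If $\nu(\mathbb R^N)=\omega_n$, take $\omega_n\mu=(1-1/j)\,\nu|_{B_j}$ and let $j\to\infty$. This proves (13) in that case. For the general case, dilate $\mathbb R^N$ by a factor $\lambda$ and multiply both image measures by $\lambda^n$. This leaves $S_\nu$ unchanged and multiplies $|\delta V|$ by $\lambda^{n-1}$. ∎

**Proof of Theorem 2.** The inequality is (13) with $\nu=\|V\|$. Flat balls give equality. Conversely, suppose that equality holds.

Assume first that $\operatorname{spt}\|V\|$ lies in no affine $n$-plane. The integral term of $S_{\|V\|}$ is then positive at every $(x,P)$. It is lower semicontinuous by Fatou's lemma. So it is at least some $c_0>0$ on $B\times\mathbb G$, where $B$ is a fixed closed ball with $\|V\|(B)>0$.

Let $\nu$ equal $\|V\|/(1+c_0)$ on $B$ and $\|V\|$ elsewhere. Outside $B$, the density is unchanged. On $B$, we have $S_\nu\ge S_{\|V\|}/(1+c_0)$. Thus $S_\nu\ge1$ holds $V$-almost everywhere, while $\nu(\mathbb R^N)<\mathbf M(V)$. Now (13) contradicts equality.

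So $V$ is supported in an affine $n$-plane. By Allard's rectifiability theorem [2, 5.5], a varifold with finite first variation and density at least $1$ almost everywhere is rectifiable. Hence $V$ is that plane with a multiplicity $\theta\in BV(\mathbb R^n)$, which takes values in $\{0\}\cup[1,\infty)$. The Euclidean Sobolev inequality gives
$$|\delta V|=|D\theta|(\mathbb R^n)\ge n\omega_n^{1/n}\|\theta\|_{L^{n/(n-1)}}\ge n\omega_n^{1/n}\Big(\int\theta\Big)^{(n-1)/n}.$$
Equality in the last step makes $\theta$ the indicator of a set. By the equality case of the classical isoperimetric inequality, this set is a ball. ∎

**Proof of Theorem 1.** The varifold of $\Sigma$ has density at least $1$ almost everywhere. By the divergence theorem, $|\delta V|\le|\partial\Sigma|+\int_\Sigma|H|$. So Theorem 2 gives the inequality.

In the case of equality, $V$ is a flat ball $B$ of multiplicity one. The immersion is then an injective local diffeomorphism from the interior of $\Sigma$ into the open ball, and the image of $\partial\Sigma$ contains $\partial B$. Since $|\partial\Sigma|=|\partial B|$, the boundary is mapped into $\partial B$ and covers it once. So $\Sigma$ is the closed ball. ∎

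**Proof of Corollary 3.** (a) For almost every $t>0$, the set $\{|f|\ge t\}$ is a manifold with corners. Apply Theorem 2 to it and integrate in $t$. The coarea formula gives the left side of (a). Minkowski's inequality gives
$$\int_0^\infty|\{|f|\ge t\}|^{(n-1)/n}\,dt\ge\|f\|_{L^{n/(n-1)}}.$$

(b) The regular superlevel sets of $|f|$ satisfy the Euclidean isoperimetric inequality. The usual coarea proof of the Pólya–Szegő inequality [19] therefore gives $\int_{\mathbb R^n}|\nabla f^*|^p\le\int_\Sigma|\nabla f|^p$. Here $f^*$ is the symmetric decreasing rearrangement of $|f|$ on $\mathbb R^n$. Apply the Euclidean inequalities to $f^*$.

(c) Apply Theorem 1, in dimension $D$, to the immersion
$$\Sigma\times S^{A_1}\times\dots\times S^{A_k}\ni(x,\theta)\longmapsto(x_1\theta_1,\dots,x_k\theta_k,x_{k+1},\dots,x_N).$$
Its volume and boundary elements are $x^A$ times the product elements. Its mean curvature has norm $|H-(\nabla\log x^A)^\perp|$. Finally, $\omega_D=\prod_i|S^{A_i}|\cdot\int_{B_1^*}x^A$. ∎

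## 7. Surfaces in hyperbolic space

We prove Theorem 4 by the construction of Section 3, written in the hyperboloid model. In this section $\langle\cdot,\cdot\rangle$ is the Lorentz form of signature $(1,N)$, so $\langle x,z\rangle=\cosh d(x,z)$ on $\mathbb H^N$. The operator $\Delta_P$ is the trace of the hyperbolic Hessian on a tangent $2$-plane $P$.

For an affine function $f(x)=\langle x,\xi\rangle+\alpha$, define the quadratic form $\mathcal B(f)=\langle\xi,\xi\rangle-\alpha^2$. On $\mathbb H^N$ we have $D^2f=(f-\alpha)g$ and $|\nabla f|^2=(f-\alpha)^2-\langle\xi,\xi\rangle$. Hence, where $f>0$,
$$\Delta_P\log f=1+\frac{\mathcal B(f)+|P^\perp\nabla f|^2}{f^2}.\tag{15}$$

**The envelope.** Let $\mu$ be the area measure of $\Sigma$, normalized to mass $1$. Put
$$k=\frac{4\pi}{|\Sigma|},\qquad C=1+\frac2k,\qquad S=\sqrt{C^2-1},\qquad G=\sqrt{1+k}=\frac{C+1}S.$$
Note that $kS^2/2=C+1$. Fix $\theta\in(0,1)$. For $z,c\in\mathbb H^N$, define
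$$f_z(x)=\langle x,z\rangle-\theta,\qquad f_z^c(x)=f_z(x)+\frac2{S^2}\big(\langle z,c\rangle-\theta C\big)\big(\langle x,c\rangle-C\big).$$
The function $f_z^c$ is the $\mathcal B$-orthogonal reflection of $f_z$ along $\langle\cdot,c\rangle-C$. So $\mathcal B(f_z^c)=\mathcal B(f_z)=1-\theta^2>0$. By the reverse Cauchy–Schwarz inequality, $f_z^c$ has no zero on $\mathbb H^N$. It equals $f_z$ where $\langle x,c\rangle=C$, so it is positive. Put
$$v=\int\log f_z\,d\mu(z),\qquad v_c=\int\log f_z^c\,d\mu(z)+k\log\frac{1+\langle\cdot,c\rangle}{1+C}.$$
By (15),
$$\Delta_Pv_c\ge1+k,\qquad\Delta_Pv\ge1+\sigma_\theta,\qquad\text{where }\ \sigma_\theta=\int\frac{1-\theta^2}{f_z^2}\,d\mu(z).$$
Define
$$w(x)=\max\{v_c(x):\ \langle x,c\rangle\le C\}.$$
This function is continuous. Also $w\ge v$, because $v_c(x)=v(x)$ when $\langle x,c\rangle=C$.

**Claim.** At each $x$, the function $w$ has a support $\varphi$ with $|\nabla\varphi(x)|\le G$ and $\Delta_P\varphi(x)\ge1+\min\{k,\sigma_\theta(x)\}$ for all $P$.

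To prove this, for given $x$ and $c$ write
$$u=\langle x,c\rangle,\quad Z=\int\frac{z}{f_z^c(x)}\,d\mu,\quad\Gamma=\frac2{S^2}\int\frac{\langle z,c\rangle-\theta C}{f_z^c(x)}\,d\mu,\quad\lambda=\Gamma+\frac k{1+u}.$$
The differentials of $v_c(x)$ in $x$ and in $c$ are
$$d_xv_c=\langle Z+\lambda c,\cdot\rangle,\qquad d_cv_c=\Big\langle\lambda x-\frac{2(C-u)}{S^2}Z,\cdot\Big\rangle.\tag{16}$$
Expanding the numerator in $C=\int Cf_z^c(x)/f_z^c(x)\,d\mu$ gives
$$C=\langle Z,Cx-c\rangle+\big(\tfrac12S^2-C(C-u)\big)\Gamma.\tag{17}$$

*Case 1: $w(x)>v(x)$.* A maximizer $c$ has $u<C$, so $v_c$ is a support and $d_cv_c=0$. By (16),
$$Z=\frac{S^2\lambda}{2(C-u)}\,x+\gamma c$$
for some real $\gamma$. Substituting in (17) gives
$$C=(Cu-1)(\Gamma+\gamma)+\frac{C+1}{1+u}.$$
Since $Cu>1$, this means $\Gamma+\gamma=1/(1+u)$. Therefore $d_xv_c=\frac{1+k}{1+u}\langle c,\cdot\rangle$ on $T_x\mathbb H^N$, and
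$$|\nabla v_c(x)|=(1+k)\sqrt{\frac{u-1}{u+1}}\le(1+k)\sqrt{\frac{C-1}{C+1}}=G.$$

*Case 2: $w(x)=v(x)$.* Then $v$ is a support. For every unit tangent vector $e$ at $x$, the point $c=Cx-Se$ is a maximizer, with $u=C$. Moving $c$ towards $x$ cannot increase $v_c(x)$, so (16) gives $\lambda\ge0$. Here $dv(e)=\langle Z,e\rangle$, and (17) becomes
$$S\,dv(e)=C-\tfrac12S^2\Gamma=C+1-\tfrac12S^2\lambda\le C+1.$$
Thus $|\nabla v(x)|\le G$. The claim is proved.

**Conclusion.** On $\Sigma$ consider the Lipschitz function $F=1+\min\{k,\sigma_\theta\}-G|H|$. We show that
$$\int_\Sigma F\le G|\partial\Sigma|.\tag{18}$$
If not, the same inequality fails on some component of $\Sigma$. On that component, as in [6, 7], we solve the Neumann problem
$$\Delta_\Sigma\phi=F-\eta,\qquad\partial_\nu\phi=G+\eta,$$
where the compatibility condition determines a constant $\eta>0$. The solution is $C^2$ up to the boundary.

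At a maximum point of $w-\phi$, let $\varphi$ be the support from the claim. Then $\varphi-\phi$ also has a local maximum there. The point is not on the boundary, since $\partial_\nu\varphi\le G<\partial_\nu\phi$. It is not in the interior, since there
$$\Delta_\Sigma\varphi=\Delta_{T\Sigma}\varphi+d\varphi(H)\ge F>\Delta_\Sigma\phi.$$
This contradiction proves (18).

Finally let $\theta\to1$. Rescale by $\sqrt{1-\theta}$ around an interior point of $\Sigma$. Fatou's lemma gives
$$\liminf_{\theta\to1}\sigma_\theta\ge\frac1{|\Sigma|}\int_{\mathbb R^2}\frac{2\,dz}{(1+|z|^2/2)^2}=k.$$
So (18) yields $(1+k)|\Sigma|\le\sqrt{1+k}\,\big(|\partial\Sigma|+\int_\Sigma|H|\big)$. Since $(1+k)|\Sigma|^2=|\Sigma|^2+4\pi|\Sigma|$, this is Theorem 4. ∎
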